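\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newcommand{\proj}{\mathbb P}
\newcommand{\eff}{\mathbb F}
\newcommand{\cv}{\mathcal V}
\newcommand{\ce}{\mathcal E}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\ab}{(\al,\be)}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\irr}{\operatorname{irr}}

\begin{document}
\title{Counting Curves of Any Genus in Families of Toric Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the equivariant class of every Severi variety of a toric surface,
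with no restriction on the number of nodes. For $\proj^2$ and the rational ruled
surfaces $\eff_n$, the classes obey the recursion of Caporaso--Harris and Vakil
with one linear factor inserted (Theorem \ref{recursion}). On any toric surface,
the Severi variety degenerates to a sum of coordinate subspaces, one for each of
Mikhalkin's lattice paths, taken with his multiplicity (Theorem \ref{paths}).
We deduce the number of plane curves of any degree and genus in $\proj^r$ that
meet given general linear spaces, and the number of multitangent planes of a
general hypersurface. The recursion also computes the node polynomials of
Kleiman and Piene for arbitrary families of surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The degree of a Severi variety counts curves on one fixed surface. If the surface
moves, as the plane of a plane curve in $\proj^3$ does, one needs the
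\emph{equivariant class} of the Severi variety. This is a polynomial whose leading
coefficient is the Severi degree. We compute it by a recursion for $\proj^2$ and
$\eff_n$ (Theorem \ref{recursion}), and by a sum with non-negative coefficients
for every toric surface (Theorem \ref{paths}). The second formula comes from a
degeneration of the Severi variety itself: Mikhalkin's lattice paths index the
components of the limit. Enumerative consequences are collected in Theorem
\ref{counts} and Section \ref{universal}.

Questions of this kind are classical. G. Salmon counted the tritangent planes of
a surface, and H. Schubert counted conics and plane cubics in space ([Sc]).
I. Vainsencher ([Va]) and S. Kleiman and R. Piene ([KP]) found the class of the
$\de$-nodal locus in a family of surfaces for $\de\le6$ and $\de\le8$.
T. Laarakker proved the conjecture of Kleiman and Piene that universal formulas
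exist for every $\de$ when the curves are sufficiently ample. He applied it to
$\de$-nodal plane curves of degree $d\ge\de$ in $\proj^3$ ([La]). At the other
extreme, R. Mukherjee, A. Paul and R. K. Singh counted the rational plane curves
in $\proj^3$ ([MPS]). On a fixed surface, all genera are covered by the recursions
of L. Caporaso and J. Harris for $\proj^2$ ([CH]) and of R. Vakil for $\eff_n$
([V]), and by G. Mikhalkin's lattice paths ([M]). Virtual localization ([GP])
gives access in principle to the equivariant classes as well, through sums of
Hodge integrals with many cancellations. The formulas below involve no integrals
and no signs.

The idea is to cut the Severi variety only by hyperplanes that the torus
preserves. For an abstract invariant variety, successive sections of this kind
compute an initial term of the Chow form (M. Kapranov, B. Sturmfels and
A. Zelevinsky, [KSZ]) and the equivariant class (A. Knutson, [Kn]). What is new
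here is the determination of these sections for Severi varieties. The hyperplanes
of [CH] and [V] are not invariant, because they involve general points of a curve
$E$. We show that all these points may collide at a fixed point of the torus
without creating excess components. The multiplicity computations of [CH], [V]
and [M] are used as input.

The method has definite limits. Outside the range of the universal formulas, it
applies only to families whose fibers are all the same toric surface. It gives
nothing for the blow-up of $\proj^2$ at ten general points, where even the
dimensions of the Severi varieties are unknown.

\subsection{Background}
The ground field is $\mathbb C$. The genus $g$ of a reduced curve is defined by
$1-g=\chi(\mathcal O)$ on its normalization. In particular the empty curve has
genus $1$.

Let $A$ be a finite set of monomials, and let $\proj(A)$ be the space of
polynomials $\sum_{a\in A}c_a\,a$ up to scalars. Suppose that a torus $T$,
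containing the scalars, acts on these monomials with distinct weights $\wt a$.
Let $V$ be a $T$-invariant cycle on $\proj(A)$. The affine cone over $V$ has a
class $P(V)$ in the equivariant Chow ring of $\mathbb C^A$, which is a polynomial
ring ([EG]). Signs are fixed by giving the hyperplane $c_a=0$ the class $\wt a$.
Put
$$
M(V)=P(V)\Big/\prod_{a\in A}\wt a .
$$
This rational function does not change if $A$ is enlarged. The weight of the
scalars is called $h$. Setting the other variables to zero gives
$M(V)=\deg V/h^{\dim V+1}$.

Let $S$ be $\proj^2$ with coordinates $X,Y,Z$, or $\eff_n$ with Cox coordinates
$X,Y,Z,W$. In the second case $X$ and $Y$ define fibers, of class $F$, and $Z$ and
$W$ define disjoint sections of squares $-n$ and $n$. In both cases let
$$
E=\{Z=0\},\qquad p=\{X=Z=0\}\in E .
$$
We give $X,Y,Z,W$ the weights $x,y,z,0$. Thus $X^iY^jZ^kW^l$ has weight
$$
\wt{i\,j\,k}=h+ix+jy+kz .
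$$

We use the notation of [CH] and [V] for sequences $\al=(\al_1,\al_2,\dots)$ of
non-negative integers: $|\al|=\sum\al_i$, $I\al=\sum i\al_i$,
$I^\al=\prod i^{\al_i}$, $\binom{\al}{\al'}=\prod\binom{\al_i}{\al'_i}$, and $e_k$
is the $k$th unit sequence. Fix a divisor class $D$, an integer $g$, sequences
with $I\al+I\be=D\cdot E$, and points
$\Ga=(p_{ij})_{1\le j\le\al_i}\in E^{|\al|}$. Consider the reduced curves of genus
$g$ in $|D|$, without $E$ as a component, on whose normalization $E$ pulls back to
\begin{equation}\label{contact}
\sum_{i}\sum_{j\le\al_i}i\,q_{ij}+\sum_i\sum_{j\le\be_i}i\,r_{ij},
\end{equation}
where the points are distinct and $q_{ij}$ lies over $p_{ij}$. The closure of this
locus is the generalized Severi variety $V^{D,g}(\al,\be,\Ga)$. For general $\Ga$
it is empty or of pure dimension
$$
\Up=-(K_S+E)\cdot D+|\be|+g-1 .
$$
The ordinary Severi variety $V^{D,g}$ is the case $\al=0$, $\be=(D\cdot E)e_1$.

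Let $\cv^{D,g}\ab\subset|D|\times E^{|\al|}$ be the closure of the family of these
varieties over general $\Ga$. We will see in Section \ref{dimension} that all its
fibers have dimension $\Up$. Its fiber over $(p,\dots,p)$, with intersection
multiplicities, is therefore an invariant cycle $V_0^{D,g}\ab$ of dimension $\Up$.
Write $M^{D,g}\ab=M(V_0^{D,g}\ab)$. When $\al=0$ no specialization takes place. We
abbreviate $M(V^{D,g})$ and $P(V^{D,g})$ to $M^{D,g}$ and $P^{D,g}$.

\begin{tm}\label{recursion}
If $\Up>0$, then
\begin{align*}
(h+I\al\cdot x+I\be\cdot y)\,M^{D,g}\ab
={}&\sum_{\be_k>0}k\,M^{D,g}(\al+e_k,\be-e_k)\\
&+\sum I^{\be'-\be}\binom{\al}{\al'}\binom{\be'}{\be}\,
M^{D-E,g'}(\al',\be')\Big|_{h\mapsto h+z}.
\end{align*}
The last sum runs over $\al'\le\al$ and $\be'\ge\be$ with
$I\al'+I\be'=(D-E)\cdot E$, and $g'=g+1-|\be'-\be|$. If $\Up=0$, the only non-zero
values are $M^{0,1}(0,0)=1/h$ and, on $\eff_n$,
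$M^{kF,1-k}(ke_1,0)=1/(h+kx)$.
\end{tm}

Each term on the right has $\Up$ smaller by one, so the theorem determines all the
classes. At $x=y=z=0$ and $h=1$ it is the recursion of [CH] and [V].

Now let $\De\subset\mathbb R^2$ be any convex lattice polygon. Let
$A=\De\cap\mathbb Z^2$, with weights $\wt a=h+a_1x+a_2y$, and put
$N=\#(\partial\De\cap\mathbb Z^2)+g-1$. The Severi variety
$V^{\De,g}\subset\proj(A)$ is the $N$-dimensional part of the closure of the locus
of reduced curves of genus $g$ in $(\mathbb C^*)^2$ with Newton polygon $\De$.

Order $A$ by a linear function $\la$ that is injective on $\mathbb Z^2$. A
\emph{lattice path} of length $N$ is a chain $\ga=(\ga_0<\dots<\ga_N)$ from the
least to the greatest element of $A$. Mikhalkin's multiplicity is
$\mu(\ga)=\mu_+(\ga)\mu_-(\ga)$, where the factors are defined for paths of any
length as follows. If the first left turn of $\ga$ is at $\ga_k$, then
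$$
\mu_+(\ga)=2\operatorname{Area}(\ga_{k-1},\ga_k,\ga_{k+1})\,\mu_+(\ga')
+\mu_+(\ga'').
$$
Here $\ga'$ omits $\ga_k$, and $\ga''$ replaces it by
$\ga_{k-1}+\ga_{k+1}-\ga_k$. The last term is dropped if this point is outside
$\De$. A path without left turns has $\mu_+=1$ if it runs clockwise along
$\partial\De$ skipping no lattice point, and $\mu_+=0$ otherwise. The factor
$\mu_-$ is the mirror image. Let $\proj(\ga)\subset\proj(A)$ be the span of the
monomials of $\ga$.

\begin{tm}\label{paths}
There is a one-parameter group of diagonal automorphisms of $\proj(A)$ under which
the limit cycle of $V^{\De,g}$ is $\sum_\ga\mu(\ga)\,\proj(\ga)$, summed over the
lattice paths of length $N$. Moreover
$$
P(V^{\De,g})=\sum_\ga\mu(\ga)\prod_{a\in A\setminus\ga}\wt a .
$$
\end{tm}

In particular, the whole polynomial on the right is independent of $\la$.
Mikhalkin's formula is its leading coefficient.

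These polynomials give the class of the relative Severi variety in any bundle of
toric surfaces with structure group $T$. We state the consequences for planes. Let
$d\ge2$ and $\de=\binom{d-1}2-g$. Write $c_i$ and $\sigma_i$ for the elementary and
complete symmetric polynomials in $x,y,z$. Let $\Res$ denote the coefficient of
$h^{-1}$ in the expansion at $h=\infty$.

\begin{tm}\label{counts}
\begin{enumerate}
\item[(a)] The polynomial $P^{d,g}$ is symmetric in $x,y,z$. Let $\ce$ be a vector
bundle of rank three on a smooth variety, with Chern roots $x,y,z$. On the bundle
$\proj(\Sym^d\ce)$ of ternary forms up to scalars, let $h=c_1(\mathcal O(1))$.
Then the relative Severi variety has class $P^{d,g}$.
\item[(b)] Let $G$ be the Grassmannian of planes in $\proj^r$, and let $\ce$ be the
bundle of linear forms on the planes. Take general linear spaces of codimensions
$a_i$, where $2\le a_i\le r$ and $\sum(a_i-1)=3d+g-1+\dim G$. The number of reduced
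plane curves of degree $d$ and genus $g$ meeting all of them is
$$
\int_G\Res\Big(M^{d,g}\prod_i(h\,\sigma_{a_i-2}+d\,\sigma_{a_i-1})\Big).
$$
\item[(c)] If $\de=\dim G$, a general hypersurface of degree $d$ in $\proj^r$ has
exactly $\int_GP^{d,g}|_{h=0}$ plane sections that are $\de$-nodal.
\end{enumerate}
\end{tm}

The same statements hold for irreducible curves, with the classes computed in
Section \ref{irreducible}.

\subsection{Examples}
We first compute the class of singular conics. For lines, Theorem \ref{recursion}
gives
$$
M^{1,0}(e_1,0)=\frac1{\wt{100}\wt{001}},\qquad
M^{1,0}(0,e_1)=\frac1{\wt{010}\wt{100}\wt{001}}.
$$
For $d=2$ and $g=-1$ it then gives
\begin{align*}
\wt{200}\,M^{2,-1}(2e_1,0)&=\frac2{\wt{101}\wt{002}},\\
\wt{110}\,M^{2,-1}(e_1,e_1)&=M^{2,-1}(2e_1,0)+\frac1{\wt{011}\wt{101}\wt{002}},\\
\wt{020}\,M^{2,-1}(0,2e_1)&=M^{2,-1}(e_1,e_1).
\end{align*}
Hence $P^{2,-1}=2\wt{011}+\wt{200}=3h+2c_1$, the class of a symmetric determinant.
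In the same way,
\begin{align*}
P^{3,0}&=2\wt{300}+3\wt{021}+4\wt{111}+\wt{201}+2\wt{012}=12h+12c_1,\\
P^{3,-1}&=21h^2+42hc_1+18c_1^2+9c_2,\\
P^{3,-2}&=15h^3+45h^2c_1+h(40c_1^2+15c_2)+12c_1^3+6c_1c_2+27c_3,\\
P^{4,1}&=225h^2+600hc_1+360c_1^2+120c_2,\\
P^{4,0}&=675h^3+2700h^2c_1+h(3280c_1^2+960c_2)\\
&\qquad+1248c_1^3+944c_1c_2+1008c_3 .
\end{align*}
The symmetry in $x,y,z$ is not visible in the recursion.

On the space of planes in $\proj^3$ we have $c_i=c_1^i$ and $\int c_1^3=1$.
Theorem \ref{counts}(c) therefore gives $12+6+27=45$ tritangent planes for a cubic
surface and $1248+944+1008=3200$ for a quartic surface. These are the classical
values. Table \ref{table} lists the first cases of Theorem \ref{counts}(b).

\begin{table}[ht]
\footnotesize
\begin{tabular}{c|rrrrrrr}
 &$\de=0$&$1$&$2$&$3$&$4$&$5$&$6$\\ \hline
$d=2$&92&140\\
$d=3$&1500&12960&15660&7280\\
$d=4$&11780&258300&1721700&4057340&3071796&1303500&261800
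\end{tabular}
\medskip
\caption{Plane curves of degree $d$ in $\proj^3$ with $\de$ nodes, possibly
reducible, meeting $d(d+3)/2+3-\de$ general lines.}\label{table}
\end{table}

These small cases are within reach of earlier methods and serve as checks. The
closest earlier results are the following.
\begin{itemize}
\item The numbers $92$, $140$ and $12960$ are Schubert's. For $r=3$, Theorem
\ref{counts}(b) covers the range between the cases of few nodes ([La]) and of
genus zero ([MPS]).
\item For one node, Theorem \ref{paths} describes an extreme monomial of the
discriminant. All the extreme monomials were found by I. Gelfand, Kapranov and
Zelevinsky ([GKZ]).
\item J. J. Yang described certain initial schemes of Severi varieties inside the
dense torus of $\proj(A)$, and related them to multiplicities of tropical curves
([Y]). The limit in Theorem \ref{paths} consists of coordinate subspaces.
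\item A. Gathmann and H. Markwig derived the numerical recursion of [CH] from
lattice paths ([GM]).
\item The analogous problem for binary forms with multiple roots was solved by
L. Feh\'er, A. N\'emethi and R. Rim\'anyi ([FNR]).
\end{itemize}

\section{Dimension counts}\label{dimension}

Fix $D,g,\al,\be$ and write $\cv=\cv^{D,g}\ab$. Let $(C,\Ga)\in\cv$, and let $f$ be
an equation of $C$. The binary form $f|_E$ is divisible by the equation $l_\Ga$ of
$\sum i\,p_{ij}$, since this is a closed condition. Write $f|_E=l_\Ga\,\varphi$.
For $q\in E$, let $H(\Ga,q)$ be the linear condition $\varphi(q)=0$. If
$q\notin\Ga$, it says that $C$ passes through $q$. It holds whenever $C$ contains
$E$.

\begin{tm}\label{bigdim}
For all $\Ga\in E^{|\al|}$ and $q\in E$, with arbitrary coincidences among the
points,
$$
\dim\big(\cv_\Ga\cap H(\Ga,q)\big)\le\Up-1 .
$$
Consequently, if $\cv$ is not empty, every fiber $\cv_\Ga$ has pure dimension $\Up$.
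\end{tm}

Put $\nu(D)=-(K_S+E)\cdot D$. Then $\nu(E)=2$, and $\nu\ge1$ on every curve. We use
the following estimate.

\begin{lm}[{[V, Theorem 2.1(a)]}]\label{zariski}
Let $\Sigma\subset E$ be finite. Consider the integral curves other than $E$, of
class $D_0$ and genus $g_0$, whose normalization has at most $b$ points over
$E\setminus\Sigma$. They form a family of dimension at most $\nu(D_0)+g_0-1+b$.
\end{lm}

The cited theorem covers both $\proj^2$ and $\eff_n$, and allows the assigned
points to coincide. The curves in the lemma lie in finitely many generalized
Severi varieties with assigned points in $\Sigma$.

\begin{proof}[Proof of Theorem \ref{bigdim}]
Let $\Sigma$ consist of $q$ and the points of $\Ga$. Take
$C\in\cv_\Ga\cap H(\Ga,q)$ and write $C=mE+\sum m_jC_j$, with distinct integral
curves $C_j\ne E$. Let $g_j$ be the genus of $C_j$, and let $b_j$ be the number of
points of its normalization over $E\setminus\Sigma$. There are finitely many
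possibilities for these numerical data. By Lemma \ref{zariski} it suffices to prove
\begin{equation}\label{goal}
\sum_j\big(\nu(C_j)+g_j-1+b_j\big)\le\Up-1 .
\end{equation}

Choose an arc in $\cv$ through $(C,\Ga)$ whose other points are reduced curves of
genus $g$ satisfying \eqref{contact}. After a base change, stable reduction gives a
family of nodal curves $\mathcal B$ over the arc and a map $\pi:\mathcal B\to S$.
The $q_{ij}$ and $r_{ij}$ extend to disjoint sections through smooth points. The
central fiber $B$ has arithmetic genus $g$, and $\pi_*B=C$. No connected component
of $B$ is contracted. The horizontal components of the Cartier divisor $\pi^*E$
are the marked sections.

Let $B'$ be the union of the components of $B$ that are contracted or map onto
$E$. Let $B_1,B_2,\dots$ be the normalizations of the others. Suppose $B_l$ has
genus $g(B_l)$ and has $t_l$ points over $E\setminus\Sigma$. If $B_l$ covers $C_j$
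with degree $d_l$, then $t_l\ge b_j$, and by Riemann--Hurwitz
$$
\nu(\pi_*B_l)+g(B_l)-1\ \ge\ d_l\big(\nu(C_j)+g_j-1\big)\ \ge\
\nu(C_j)+g_j-1\ \ge\ 0 .
$$
So the left side of \eqref{goal} is at most
\begin{equation}\label{first}
\nu(D)-2m+\sum_l\big(g(B_l)-1\big)+\sum_lt_l .
\end{equation}

For each connected component $R$ of $B'$ we introduce four numbers:
\begin{itemize}
\item $m_R$, its degree over $E$, so that $\sum m_R=m$;
\item $n_R$, the number of nodes joining $R$ to the rest of $B$;
\item $n'_R$, the number of those nodes that lie over $E\setminus\Sigma$;
\item $\rho_R$, the number of points $r_{ij}$ on $R$.
\end{itemize}
Of the points $r_{ij}$ not on $B'$, let $\rho_1$ lie over $\Sigma$ and $\rho_0$
over $E\setminus\Sigma$. Thus $|\be|=\rho_0+\rho_1+\sum\rho_R$. The genus formula
for nodal curves gives
$$
g-1\ \ge\ \sum_l\big(g(B_l)-1\big)+\sum_R\big(p_a(R)-1+n_R\big).
$$
A point of $B\setminus B'$ over $E$ lies on a horizontal component of $\pi^*E$, so
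it is a marked point. If it is not over $\Sigma$, it is one of the $r_{ij}$. Hence
$\sum t_l=\rho_0+\sum n'_R$. It follows that \eqref{first} is at most
$$
\Up-\rho_1-\sum_R\ep_R,\qquad
\ep_R=2m_R+p_a(R)-1+(n_R-n'_R)+\rho_R .
$$

There are three cases for $R$.
\begin{enumerate}
\item[(i)] If $m_R\ge1$, then $\ep_R\ge1$.
\item[(ii)] If $R$ is contracted to a point not in $E\setminus\Sigma$, then
$n'_R=0$ and $n_R\ge1$. So $\ep_R\ge\rho_R$.
\item[(iii)] Suppose $R$ is contracted to a point of $E\setminus\Sigma$. Then $R$
carries a marked point. Otherwise, near $R$, the divisor $\pi^*E$ would be
non-zero, supported on $R$, and of degree zero on each component of $R$. This is
impossible, as the intersection form on $R$ is negative definite. The marked point
is some $r_{ij}$, so $\rho_R\ge1$ and $\ep_R\ge0$.
\end{enumerate}

Thus every $\ep_R\ge0$, and \eqref{goal} follows from (i) if $m\ge1$. If $m=0$,
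then $\varphi\ne0$, and by continuity its divisor is $\sum i\,\pi(r_{ij})$. Since
$\varphi(q)=0$, some $r_{ij}$ lies over $q\in\Sigma$. Then either $\rho_1\ge1$, or
$\rho_R\ge1$ for some $R$ of type (ii). This proves \eqref{goal}.

The fiber $\cv_\Ga$ is projective and $H(\Ga,q)$ is one linear condition, so
$\dim\cv_\Ga\le\Up$. Every component of $\cv_\Ga$ has dimension at least $\Up$,
because $\cv$ has pure dimension $\Up+|\al|$.
\end{proof}

\section{Hyperplane Sections at a Fixed Point}

We start from the cycle form of the numerical recursion. For $\proj^2$ it is
[CH, Theorems 1.2 and 1.3]. For $\eff_n$, and again for $\proj^2$, it is the
push-forward to $|D|$ of [V, Theorem 3.1 and Propositions 4.1 and 5.2].

\begin{tm}[Caporaso--Harris, Vakil]\label{chv}
Let $\Up>0$, and let $\Ga$ and $q$ be general. The hyperplane of curves through
$q$ cuts on $V^{D,g}(\al,\be,\Ga)$ the cycle
\begin{multline*}
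\sum_{\be_k>0}k\,V^{D,g}(\al+e_k,\be-e_k,\Ga\cup\{q\})\\
+\sum I^{\be'-\be}\binom{\be'}{\be}\big(E+V^{D-E,g'}(\al',\be',\Ga')\big).
\end{multline*}
The last sum runs over $\al',\be',g'$ as in Theorem \ref{recursion}, and over the
$\binom{\al}{\al'}$ subcollections $\Ga'\subset\Ga$ of type $\al'$.
\end{tm}

Let $a\ab$ be the monomial of class $D$ in which $X,Y,Z$ have exponents
$I\al,I\be,0$.

\begin{pr}\label{section}
Let $\Up>0$. The hyperplane $c_{a\ab}=0$ contains no component of
$V^{D,g}_0\ab$, and cuts on it the cycle
$$
\sum_{\be_k>0}k\,V_0^{D,g}(\al+e_k,\be-e_k)
+\sum I^{\be'-\be}\binom{\al}{\al'}\binom{\be'}{\be}
\big(E+V_0^{D-E,g'}(\al',\be')\big).
$$
\end{pr}

\begin{proof}
Let $Q=E^{|\al|}\times E$ be the space of pairs $(\Ga,q)$. The curves with
$l_\Ga$ dividing $f|_E$ form a projective bundle over $Q$, which contains
$\cv\times E$. On this bundle, $\varphi(q)$ is a section $s$ of a line bundle.

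By Theorem \ref{bigdim}, $s$ vanishes on no component of $\cv\times E$. Its divisor
there has pure dimension $\Up-1+\dim Q$, and all its fibers over $Q$ have dimension
at most $\Up-1$. So every component of the divisor dominates $Q$, and the divisor
is determined by its general fiber. By Theorem \ref{chv}, it is the sum of the
families $\cv^{D,g}(\al+e_k,\be-e_k)$ and $E+\cv^{D-E,g'}(\al',\be')$, with the
coefficients stated there. The latter families are pulled back along the
projections $Q\to E^{|\al'|}$.

Apply the Gysin map of the point $(p,\dots,p)$ in the smooth variety $Q$. It
commutes with intersection by the divisor of $s$ ([F, Theorem 6.4]). All these
intersections are proper by Theorem \ref{bigdim}, so we obtain an equality of
cycles. The $\binom\al{\al'}$ projections of type $\al'$ contribute equal terms.
Finally, at this point $l_\Ga=X^{I\al}$, and $\varphi(p)$ is the coefficient of
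$Y^{I\be}$ in $\varphi$. That coefficient is $c_{a\ab}$.
\end{proof}

\section{Chains of Monomials}

This section adapts the arguments of [KSZ] and [Kn] to our notation. Let $A$ be
totally ordered, and let $U\subset\proj(A)$ be an irreducible $T$-invariant variety
of dimension $N$. Let $\tp U$ be the greatest $a$ such that $c_a$ does not vanish
on $U$.

For chains $\ga=(\ga_0<\dots<\ga_N)$ in $A$, define integers $m_U(\ga)\ge0$ by
induction, extending linearly to cycles. If $N=0$, then $U$ is a monomial; this
one-term chain has multiplicity $1$ and all others have multiplicity $0$. If $N>0$,
put $b=\tp U$ and let $\partial U$ be the cycle cut on $U$ by $c_b=0$. Set
$$
m_U(\ga)=\begin{cases}
m_{\partial U}(\ga_0,\dots,\ga_{N-1})&\text{if }\ga_N=b,\\
0&\text{otherwise.}\end{cases}
$$

\begin{pr}\label{chains}
Let $U$ be an effective invariant cycle of dimension $N$.
\begin{enumerate}
\item[(a)] $M(U)=\sum_\ga m_U(\ga)\prod_{a\in\ga}\wt a^{-1}$.
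\item[(b)] The cycle $\sum_\ga m_U(\ga)\,\proj(\ga)$ is the limit of $U$ under a
one-parameter group of diagonal automorphisms.
\end{enumerate}
\end{pr}

\begin{proof}
For irreducible $U$ with $N>0$ we have $\wt b\,M(U)=M(\partial U)$. For a monomial
$a$ we have $M=1/\wt a$. This proves (a).

The Chow form $R_U$ is a polynomial in $N+1$ linear forms $u_0,\dots,u_N$. It is
homogeneous of degree $\deg U$ in the maximal minors $[\ga]$ of their matrix of
coefficients. The Chow form of $\proj(\ga)$ is $[\ga]$. Each $a\in A$ defines a
grading, by the number of minors containing $a$. Let $\operatorname{in}R_U$ be the
highest part of $R_U$ when these gradings are compared lexicographically, beginning
with the greatest $a$. We claim that, up to a non-zero scalar,
$$
\operatorname{in}R_U=\prod_\ga[\ga]^{m_U(\ga)} .
$$
Both sides are multiplicative in $U$, so let $U$ be irreducible. The case $N=0$ is
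clear. For $N>0$, no $a>b$ occurs in $R_U$. Let $R'$ be the part of $R_U$ in which
every minor contains $b$. The substitution $u_0=c_b$ kills $R_U-R'$, and it turns
$R_U$ into $R_{\partial U}\ne0$. So $R'$ is non-zero, and up to sign it is obtained
from $R_{\partial U}$ by adding $b$ to each minor. The claim follows by induction.

For integer weights on $A$ that increase fast enough, $\operatorname{in}R_U$ is the
part of $R_U$ of highest weight. This proves (b).
\end{proof}

\section{Multiplicity of a Lattice Path}

We now identify $m_U(\ga)$ for $U=V^{\De,g}$. This variety, its components and
their successive sections are defined over $\overline{\mathbb Q}$.

Let $K$ be the field of Hahn series in $t$ with complex coefficients and real
exponents, with $\log|t|=-1$. Choose algebraically independent complex numbers
$\xi_i,\eta_i$. Write $\la=(\la_1,\la_2)$. For real numbers $\tau_i$, put
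$$
p_i=(\xi_i\,t^{-\tau_i\la_1},\ \eta_i\,t^{-\tau_i\la_2})\in(K^*)^2,
$$
and let $H_i$ be the hyperplane of curves through $p_i$. The points $p_i$ are
generic over $\overline{\mathbb Q}$. So for any $U$ of dimension $N$ defined over
$\overline{\mathbb Q}$, the intersection $U(\tau)=U\cdot H_1\cdots H_N$ is proper.
It misses every subvariety of smaller dimension defined over
$\overline{\mathbb Q}$.

For a polynomial $f$ over $K$, consider the monomials $a$ that maximize
$$
|c_a\,p_i^a|=|c_a|\exp(\tau_i\la(a)).
$$
The least and the greatest of them form the \emph{$i$th step} of $f$. We say that
$f$ \emph{follows} the chain $\ga$ if its $i$th step is $(\ga_{i-1},\ga_i)$ for
$1\le i\le N$. For $N=0$, a monomial follows the chain consisting of itself. The
notation $\tau_1\ll\dots\ll\tau_N$ means that each $\tau_i$ is sufficiently large
in terms of the previous ones.

\begin{tm}[Mikhalkin]\label{mikhalkin}
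For $\tau_1\ll\dots\ll\tau_N$, each of the $\deg V^{\De,g}$ curves of $V^{\De,g}$
through $p_1,\dots,p_N$ follows a lattice path. Exactly $\mu(\ga)$ of them follow
$\ga$.
\end{tm}

This is [M, Theorems 1 and 2], for the collinear configuration used in the proof of
Theorem 2 there. For the correspondence theorem over a non-archimedean field, see
[Sh] and [T]. The $i$th step is the edge of the dual subdivision corresponding to
the edge of the tropical curve through the $i$th point.

\begin{pr}\label{mult}
Let $U$ be an irreducible invariant variety of dimension $N$, defined over
$\overline{\mathbb Q}$. Assume:
\begin{enumerate}
\item[$(*)$] for $\tau_1\ll\dots\ll\tau_N$, every point of $U(\tau)$ follows a chain
ending at $\tp U$.
\end{enumerate}
Then, for $\tau_1\ll\dots\ll\tau_N$, the part of $U(\tau)$ following $\ga$ has
degree $m_U(\ga)$.
\end{pr}

\begin{proof}
We use induction on $N$, the case $N=0$ being clear. Let $b=\tp U$ and
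$\partial U=\sum n_jU_j$. Fix $\tau_1\ll\dots\ll\tau_{N-1}$, and consider the
one-dimensional cycle $B=U\cdot H_1\cdots H_{N-1}$. The hyperplane $c_b=0$ cuts on
$B$ the cycle $\sum n_jU_j(\tau)$. Let $f_0$ be a point of $U_j(\tau)$. By
genericity, the greatest monomial of $f_0$ is $a_0=\tp U_j$.

Parametrize a branch of $B$ at $f_0$ by a disc $|s|\le r$. Choose $r$ small enough
that the following hold.
\begin{itemize}
\item Each non-zero coordinate $c_a(s)$ is $s^{k_a}$ times a unit of constant
absolute value $C_a$.
\item The first $N-1$ steps are constant on the disc.
\item The discs of different branches are disjoint in the normalization of $B$.
\end{itemize}
Then $a_0$ is the greatest monomial with $k_a=0$, and $k_b>0$.

On this disc $H_N$ has the equation $\Phi(s)=\sum_a p_N^a\,c_a(s)$. The term of
index $a$ has size $C_a|s|^{k_a}\exp(\tau_N\la(a))$. Take $\tau_N$ large. Then:
\begin{enumerate}
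\item[(i)] the term $b$ is strictly the largest on $|s|=r$;
\item[(ii)] each term $a<a_0$ is smaller than the term $a_0$ on the whole disc;
\item[(iii)] terms with equal $k_a$ have different sizes for $s\ne0$.
\end{enumerate}
By (i), $\Phi$ has exactly $k_b$ zeros in the disc. Summing over all branches and
comparing degrees, we see that these zeros make up all of $U(\tau)$.

Near $s=0$ the term $a_0$ is strictly the largest. Let $r_0$ be the least radius at
which this fails. By (iii), the largest terms at radius $r_0$ have distinct
exponents $k_a$, so they do not cancel. The Newton polygon of $\Phi$ shows that the
number of zeros with $|s|=r_0$ is the greatest of these exponents, which is
positive. By (ii), the last step of such a zero begins at $a_0$. By $(*)$, it ends
at $b$. Thus $b$ is one of the largest terms at radius $r_0$, and all $k_b$ zeros
lie on this circle.

So every point of $U(\tau)$ on the branch has the first $N-1$ steps of $f_0$,
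followed by $(a_0,b)$. By $(*)$ these steps form a chain. Hence $f_0$ follows a
chain ending at $a_0=\tp U_j$, which proves $(*)$ for each $U_j$. It also shows that
the part of $U(\tau)$ following $(\ga_0,\dots,\ga_{N-1},b)$ has the same degree as
the part of $\sum n_jU_j(\tau)$ following $(\ga_0,\dots,\ga_{N-1})$. By induction
this degree is $m_{\partial U}(\ga_0,\dots,\ga_{N-1})$.
\end{proof}

\section{The Formulas}

\begin{proof}[Proof of Theorem \ref{recursion}]
Apply $M$ to the equality of Proposition \ref{section}. The hyperplane has weight
$h+I\al\cdot x+I\be\cdot y$. Adding $E$ to a curve multiplies its equation by $Z$,
which adds $z$ to every weight. This gives the recursion.

Suppose $\Up=0$. Each component of a general curve contributes to $\Up$ the
non-negative number in Lemma \ref{zariski}. So each component has $\nu=1$ and no
unassigned contact. On $\proj^2$ the curve is therefore empty. On $\eff_n$ it
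consists of the fibers through $k$ assigned points. In that case $\cv$ is the graph
of a morphism $E^k\to|kF|$, and $V_0$ is the reduced point $X^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
For every component $U$ of $V^{\De,g}$, the monomial $\tp U$ is the greatest vertex
of $\De$. So $(*)$ holds by Theorem \ref{mikhalkin}. Proposition \ref{mult} shows
that the chain multiplicities of $V^{\De,g}$ are $\mu(\ga)$ on lattice paths and
zero on other chains. Now apply Proposition \ref{chains}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counts}]
(a) The cone over $V^{d,g}$ is invariant under $GL_3\times\mathbb G_m$. The
equivariant Chow ring of a point for this group is $\mathbb Z[h,c_1,c_2,c_3]$, and
it injects into that for $T$ ([EG]). So $P^{d,g}$ is symmetric. For any line bundle
$L$ with $c_1(L)=h$, it is the class of the associated bundle of cones in
$\Sym^d\ce\otimes L$. Take $L=\mathcal O(1)$ on $\proj(\Sym^d\ce)$ and pull back by
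the tautological section.

(b) Let $\mathcal W$ be the relative Severi variety over $G$, and let
$\mathcal C\to\mathcal W$ be the universal curve. If there are $k$ linear spaces
$\Lambda_i$, map the $k$th fiber power of $\mathcal C$ to $(\proj^r)^k$. This fiber
power is generically reduced, of pure dimension $\sum a_i$, and flat over
$\mathcal W$. By Kleiman's transversality theorem, the preimage of
$\prod\Lambda_i$ is finite and reduced, and lies over any prescribed dense open
subset of $\mathcal W$. Since $a_i\ge2$, a general $\Lambda_i$ among those meeting a
given curve meets it only once. Since $d\ge2$, a reduced curve determines its
plane. So the points of the preimage correspond to the curves being counted.

Let $\zeta$ be the hyperplane class of $\proj^r$. In the universal plane,
$\mathcal C$ has class $h+d\zeta$, and $\zeta^{j+2}$ pushes forward to $\sigma_j$.
Meeting $\Lambda_i$ is therefore the condition
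$h\sigma_{a_i-2}+d\sigma_{a_i-1}$. Finally, a polynomial $\Psi(h)$ pushes forward
from $\proj(\Sym^d\ce)$ to $\Res\big(\Psi/\prod_a\wt a\big)$. With (a), this gives
the formula.

(c) The equation of the hypersurface is a general member of a space of sections
that generates $\Sym^d\ce$. So it meets the bundle of cones transversely, and only
at $\de$-nodal curves. The number of intersection points is given by the class in
(a) with $L$ trivial.
\end{proof}

\subsection{Irreducible curves}\label{irreducible}
Let $V_{\irr}^{d,g}$ be the part of $V^{d,g}$ whose general curves are irreducible.
For an invariant cycle $V$, put
$$
J(V)=\sum_{k\ge0}\frac{s^k}{k!}\Res\big(h^kM(V)\big).
$$
This is the equivariant integral of $\exp(sh)$ over $V$, and it determines $M(V)$.

\begin{pr}
For $\proj^2$,
$$
\sum_{d\ge1,\ g\ge0}J(V^{d,g}_{\irr})\,u^dv^{g-1}
=\log\sum_{d\ge0,\ g}J(V^{d,g})\,u^dv^{g-1}.
$$
Theorem \ref{counts} holds for irreducible curves, with $P(V_{\irr}^{d,g})$ and
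$M(V_{\irr}^{d,g})$ in place of $P^{d,g}$ and $M^{d,g}$.
\end{pr}

\begin{proof}
The variety $V^{d,g}$ is the union of the images of the products
$\prod V_{\irr}^{d_i,g_i}$ under multiplication of equations. Here $\sum d_i=d$ and
$\sum(g_i-1)=g-1$. Every factor has positive dimension, so general members of the
factors are distinct curves. The degree of the multiplication map is thus the
number of permutations preserving the list $(d_i,g_i)$. The map is equivariant and
pulls $h$ back to the sum of the hyperplane classes. Hence $J$ is multiplicative,
and the exponential formula applies. The proof of Theorem \ref{counts} applies to
any union of components of $V^{d,g}$.
\end{proof}

\section{Theorem \ref{recursion} computes the node polynomials of all families}
\label{universal}

Let $\rho:\mathcal S\to B$ be a smooth projective family of surfaces with a relative
effective divisor $\mathcal C$. Let $v$ be the class of $\mathcal C$, and let
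$w_1,w_2$ be the Chern classes of the relative tangent bundle. Laarakker ([La]),
proving the conjecture of [KP], attaches to these data classes $\kappa_\de$ of
codimension $\de$ on $B$ with two properties.
\begin{itemize}
\item There are universal polynomials $b_k(v,w_1,w_2)$, weighted homogeneous of
degree $k+2$, such that
\begin{equation}\label{bell}
\sum_{\de\ge0}\kappa_\de=\exp\sum_{k\ge1}\frac{\rho_*b_k}{k!}.
\end{equation}
\item If $\mathcal C$ is the universal divisor of a sufficiently ample relative
complete linear system, then $\kappa_\de$ is the class of the closure of the
$\de$-nodal locus.
\end{itemize}
The terms of $b_k$ not involving $v$ contribute nothing, as one sees by taking
$\mathcal C$ empty. So we take $b_k$ divisible by $v$.

\begin{tm}
Every $b_k$ is determined by the classes $P^{D,g}$ of $\proj^2$ and $\eff_0$.
\end{tm}

\begin{proof}
Apply \eqref{bell} to bundles with fiber $S=\proj^2$ or $\eff_0$ over products of
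projective spaces approximating the classifying space of $T$. For sufficiently
ample $D$ we have $\kappa_\de=P^{D,\,p_a(D)-\de}$ for $\de\le k$. Take the logarithm
and localize on $S$. This shows that the classes $P^{D,g}$ determine
\begin{equation}\label{local}
\sum_{o}\frac{b_k(v_o,\ \ep_o+\ep'_o,\ \ep_o\ep'_o)}{\ep_o\ep'_o}.
\end{equation}
Here $o$ runs over the fixed points of $S$, the tangent weights at $o$ are
$\ep_o,\ep'_o$, and $v_o$ is the weight of the monomial that does not vanish at $o$.

It remains to prove injectivity. Let $b=\sum_{l\ge1}v^l\theta_l(\ep,\ep')$ be
homogeneous of degree $k+2$, with each $\theta_l$ symmetric. Suppose that
\eqref{local} vanishes for $b$ on both surfaces and for all sufficiently ample $D$.
It then vanishes identically as a polynomial in $D$.

On $\proj^2$ the three values of $v_o$ are $h+dx$, $h+dy$ and $h+dz$. As forms in
$(h,d)$, their $l$th powers are linearly independent for $l\ge2$. So $\theta_l=0$
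for $l\ge2$. For $l=1$ we get two independent linear equations on the three values
of $\theta_1$. Constant values satisfy them, so the three values are equal. This
says
$$
\theta_1(\ep,\ep')=\theta_1(-\ep,\ep'-\ep).
$$

On $\eff_0$ take $D=iF+jE$. The values of $v_o$ are $h+ix$, $h+ix+jz$, $h+iy$ and
$h+iy+jz$. Setting $y=0$ and taking the coefficient of $i$ gives
$\theta_1(\ep,\ep')=\theta_1(\ep,-\ep')$. By symmetry $\theta_1$ is even in each
variable, and so $\theta_1(\ep,\ep')=\theta_1(\ep,\ep'-\ep)$. Hence $\theta_1$ is
independent of $\ep'$, and by symmetry it is constant. Its degree is $k+1>0$, so it
is zero.
\end{proof}

\begin{thebibliography}{MPS}
\bibitem[CH]{CH} L. Caporaso and J. Harris, \emph{Counting plane curves of any
genus}, Invent. Math. 131 (1998).
\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory},
Invent. Math. 131 (1998).
\bibitem[FNR]{FNR} L. Feh\'er, A. N\'emethi and R. Rim\'anyi, \emph{Coincident root
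loci of binary forms}, Michigan Math. J. 54 (2006).
\bibitem[F]{F} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem[GM]{GM} A. Gathmann and H. Markwig, \emph{The Caporaso--Harris formula and
plane relative Gromov--Witten invariants in tropical geometry}, Math. Ann. 338
(2007).
\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky, \emph{Discriminants,
Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.
\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual
classes}, Invent. Math. 135 (1999).
\bibitem[KSZ]{KSZ} M. Kapranov, B. Sturmfels and A. Zelevinsky, \emph{Chow polytopes
and general resultants}, Duke Math. J. 67 (1992).
\bibitem[KP]{KP} S. Kleiman and R. Piene, \emph{Node polynomials for families:
methods and applications}, Math. Nachr. 271 (2004).
\bibitem[Kn]{Kn} A. Knutson, \emph{A compactly supported formula for equivariant
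localization and simplicial complexes of Bia\l ynicki-Birula decompositions}, Pure
Appl. Math. Q. 6 (2010).
\bibitem[La]{La} T. Laarakker, \emph{The Kleiman--Piene conjecture and node
polynomials for plane curves in $\proj^3$}, Selecta Math. 24 (2018).
\bibitem[M]{M} G. Mikhalkin, \emph{Enumerative tropical algebraic geometry in
$\mathbb R^2$}, J. Amer. Math. Soc. 18 (2005).
\bibitem[MPS]{MPS} R. Mukherjee, A. Paul and R. K. Singh, \emph{Enumeration of
rational curves in a moving family of $\proj^2$}, Bull. Sci. Math. 150 (2019).
\bibitem[Sc]{Sc} H. Schubert, \emph{Kalk\"ul der abz\"ahlenden Geometrie}, Teubner,
1879.
\bibitem[Sh]{Sh} E. Shustin, \emph{A tropical approach to enumerative geometry},
St. Petersburg Math. J. 17 (2006).
\bibitem[T]{T} I. Tyomkin, \emph{Tropical geometry and correspondence theorems via
toric stacks}, Math. Ann. 353 (2012).
\bibitem[Va]{Va} I. Vainsencher, \emph{Enumeration of $n$-fold tangent hyperplanes to
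a surface}, J. Algebraic Geom. 4 (1995).
\bibitem[V]{V} R. Vakil, \emph{Counting curves of any genus on rational ruled
surfaces}, arXiv preprint, September 1997 (whose numbering we use); see also
\emph{Counting curves on rational surfaces}, Manuscripta Math. 102 (2000).
\bibitem[Y]{Y} J. J. Yang, \emph{Tropical Severi varieties}, Port. Math. 70 (2013).
\end{thebibliography}
\end{document}
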